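\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Theorem]{Remark}

\newcommand{\Erw}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Leader election using records is optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alsmeyer, Kabluchko and Marynych showed that repeatedly keeping only the record holders reduces $M$ players to one in $\log^*M+O(1)$ rounds. This rule needs no synchronization: in the form used by Aspnes, it makes the players agree on a leader whatever the order in which they move, provided the order does not depend on their coins. We prove that no procedure is faster by more than a bounded number of rounds. Even if messages are unlimited and every player reads all earlier messages at each move, agreement with any fixed positive probability takes $\log^*M-O(1)$ rounds. After any fixed number of rounds, the record rule also leaves the least possible number of candidates, up to a factor $8$. The proofs rest on a random order of moves under which the states of several players remain almost uncorrelated. As an application, wait-free binary consensus against an oblivious adversary requires $(1-o(1))\log^*M$ expected steps of some process. This rules out constant-time consensus from read-write registers and determines the complexity, $\Theta(\log^*M)$, in the unit-cost snapshot model.
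\end{abstract}

\section{Introduction}\label{sec:intro}

The probabilistic literature on leader election usually fixes an elimination rule and determines how long it takes. Coin tossing and many related rules need a logarithmic number of rounds \cite{FMS,JLL,Prodinger}. Alsmeyer, Kabluchko and Marynych \cite{AKM} analyzed a much faster rule. The players stand in a line and draw independent uniform numbers, and those who beat all their predecessors go on to the next round. Starting from $M$ players, about $\log^*M$ rounds suffice, where $\log^*x=0$ for $0\le x<1$ and $\log^*x=1+\log^*(\log x)$ for $x\ge1$. The same rule drives an earlier algorithm of Aspnes \cite{Aspnes} for asynchronous agreement. We ask whether the iterated logarithm is a feature of this rule or of the problem. To make the question precise, we need a class of competing procedures, and we choose a very large one.

There are $M$ players with names $1,\ldots,M$. Player $p$ owns private random data $X_p$, and $X_1,\ldots,X_M$ are independent. The players communicate through a board, which is initially empty. Each message is signed and numbered by its author and carries a label from a countable set. In one indivisible \emph{step}, a player
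\begin{enumerate}\itemsep1pt
\item[(i)] reads the set of all earlier messages, without being told their order;
\item[(ii)] may name one label, and is then told which earlier message with this label, if any, was posted last;
\item[(iii)] posts a message whose content and label were chosen before the step.
\end{enumerate}
The \emph{state} of player $p$ consists of $p$, $X_p$ and everything $p$ has learned. A \emph{procedure} is any measurable rule by which messages, questions and announcements are computed from the current state. There is no bound on computation or on the length of messages. The record rule does not use (ii), which is included so that our lower bounds cover ordinary shared memory (Section \ref{sec:consensus}).

The order of the steps is given by a \emph{schedule}. This is a finite sequence of names, fixed independently of the $X_p$ and not disclosed to the players. Some players may stop early or never move. The $r$th step of a player is also called its round $r$. In an \emph{election with $t$ rounds}, each player who completes $t$ steps announces the name of a player who has made at least one step by then. The election \emph{succeeds} if no two announcements differ. We shall compare the following quantities:
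\begin{itemize}\itemsep2pt
\item $N_M^{(t)}$, the number of survivors after $t$ rounds of the procedure in \cite{AKM}. Thus
\begin{equation}\label{eq:N}
N_M^{(0)}:=M,\qquad N_M^{(r)}:=\xi_1^{(r)}+\ldots+\xi^{(r)}_{N_M^{(r-1)}},
\end{equation}
with independent Bernoulli variables $\xi_i^{(r)}$ of mean $1/i$.
\item $T(M):=\min\{t\in\N:N_M^{(t)}=1\}$, the duration of that procedure.
\item $T_{\rm opt}(M,q)$, the least $t$ for which some election with $t$ rounds succeeds with probability at least $q$ under every schedule.
\item $N_{\rm opt}(M,t)$, the expected number of different names announced, maximized over schedules and then minimized over all elections with $t$ rounds.
\end{itemize}

\section{Main results}\label{sec:results}

This section contains the results on elections. Their counterparts for agreement on a single bit follow in Section \ref{sec:consensus}, and the proofs in Section \ref{sec:proofs}. We write $\log^{(t)}$ for the $t$-fold iterate of the natural logarithm. Several statements involve integers $k$ and $t$ such that
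\begin{equation}\label{eq:cond}
k\ge3\qquad\text{and}\qquad 1\le t<\log^*M-\log^*(50k^2).
\end{equation}

\subsection{The time needed to agree on a leader}

We first describe the record rule in the form due to Aspnes \cite{Aspnes}. Player $p$ prepares a \emph{ticket} $(p,U_p^1,\ldots,U_p^t)$ with independent uniform numbers $U_p^r$. In its $r$th step, a player posts the ticket it currently holds. Among all tickets posted so far in $r$th steps, its own included, it then adopts the one with the largest $U^r$. After $t$ steps it announces the name on its ticket. The next statement is Aspnes's observation in the notation of \cite{AKM}.

\begin{Prop}\label{prop:records}
Under every schedule, the number of names announced in this election is stochastically at most $N_M^{(t)}$. It has the law of $N_M^{(t)}$ if all players make $t$ steps.
\end{Prop}

By \cite[Thm.~2.1]{AKM}, the sequence $(T(M)-\log^*M)_{M\in\N}$ is tight. Hence $T_{\rm opt}(M,q)\le\log^*M+O(1)$ for each $q<1$. Our first theorem supplies the matching lower bound.

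\begin{Theorem}\label{thm:time}
For every $q\in(0,1)$, the sequence $(T_{\rm opt}(M,q)-\log^*M)_{M\in\N}$ is bounded. More precisely, if \eqref{eq:cond} holds, then for every election with $t$ rounds there is a schedule under which, with probability at least $1-1/k$, at least $k$ different names are announced.
\end{Theorem}

The best achievable success probability thus rises from nearly $0$ to nearly $1$ within a bounded window around $\log^*M$.

\subsection{The number of candidates after $t$ rounds}

The record rule is also of optimal order long before a leader emerges.

\begin{Theorem}\label{thm:names}
For every fixed $t\in\N$ and all sufficiently large $M$,
$$
\tfrac18\log^{(t)}M\ \le\ N_{\rm opt}(M,t)\ \le\ \Erw N_M^{(t)}\ \le\ (1+o(1))\log^{(t)}M .
$$
\end{Theorem}

\begin{Rem}
The lower bounds in Theorems \ref{thm:time} and \ref{thm:names} are proved on average over a random schedule whose law does not depend on the procedure. By conditioning, they remain true if the players also have a common source of randomness that is independent of the schedule.
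\end{Rem}

\subsection{Players with almost nothing in common}

The reason behind these bounds can be seen in one round. Keep each member of an independent sample with probability $1/K$. The subsample is contained in the sample, and yet any function of the one has correlation at most $K^{-1/2}$ with any function of the other; compare \cite{DKS}. Someone who sees the whole sample does not know which part of it the other observer saw. So players who read the board will be almost uncorrelated if it grows by a large factor between their visits.

Among $M$ players there is room for roughly $\log M$ such readers. We use them as the sample for a second round, and continue in this way. All earlier messages remain on the board, so the messages of \emph{every} earlier round must keep multiplying until the end. This leads to the following theorem, which does not refer to any particular task.

\begin{Theorem}\label{thm:core}
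Assume \eqref{eq:cond}. There are a random schedule $\Sigma$ and random distinct players $P_1,\ldots,P_k$, each making exactly $t$ steps in $\Sigma$, with the following properties.
\begin{enumerate}
\item[\rm(a)] Each fixed player occurs in $\Sigma$ with probability at most $k^{-3}$.
\item[\rm(b)] Run any procedure under $\Sigma$, with independent data $X_1,\ldots,X_M$ that are independent of $(\Sigma,P_1,\ldots,P_k)$. Let $S_i$ be the state of $P_i$ after $t$ steps. Then
$$
\big|\Cov\big(f((S_i)_{i\in A}),\,g((S_i)_{i\in B})\big)\big|\ \le\ k^{-3}
$$
for all disjoint $A,B\subset\{1,\ldots,k\}$ and all measurable $f,g$ with values in $[-1,1]$.
\end{enumerate}
\end{Theorem}

The covariance is taken over both the data and the schedule. Hence the players can extract a shared random bit neither from their coins nor from the order of their moves.

\section{Randomized consensus}\label{sec:consensus}

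In the \emph{binary consensus problem}, the data $X_p$ consist of an input bit and private coins, and each player is to announce one bit. A procedure is \emph{valid} if, whenever all inputs are equal, no other value is announced. It is \emph{safe} if, for all inputs and schedules, almost surely no two announcements differ. It is required to be wait-free, which means that a player must finish whether or not the others keep moving. A schedule fixed independently of the coins is called an \emph{oblivious adversary}. The \emph{expected individual step complexity} is the expected number of steps a player makes until it announces, maximized over players, inputs and schedules.

Each operation of the usual shared-memory models can be carried out in one step on our board, under the same schedule. To write to a multi-writer register, post the value with the name of the register as its label. To read the register, post a blank message and use (ii). An update or scan of a single-writer snapshot object needs only (i) and (iii). The same is true of max registers, fetch-and-add and one-shot test-and-set, whose responses depend only on the set of earlier operations. A swap uses (ii) and (iii) with the same label. A player who has halted posts blank messages.

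Deterministic consensus from registers is impossible \cite{FLP,LA}. Against an adversary who sees the coins, the optimal expected total number of register operations is of order $M^2$ \cite{AC}. The study of weaker adversaries goes back to Chor, Israeli and Li \cite{CIL}. Against an oblivious adversary, Aumann \cite{Aumann} achieved expected individual step complexity $O(\log M)$. Aspnes \cite{Aspnes} improved this to $O(\log\log M)$ with registers and, using records, to $O(\log^*M)$ with unit-cost snapshots.

The closest lower bound is due to Attiya and Censor-Hillel \cite{ACH}. They show that the probability of not having finished decays at most exponentially in the number of steps per player, which is compatible with a bounded expectation. The bounds of Aspnes and Ellen \cite{AE} grow with the number of input values and are constant for two values. To our knowledge, it has remained open whether a bounded expected number of steps is possible. The answer is no.

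\begin{Theorem}\label{thm:consensus}
Assume \eqref{eq:cond} and consider a valid procedure.
\begin{enumerate}
\item[\rm(a)] If every player announces within $t$ steps, then there are inputs and a schedule for which all announcements agree with probability at most $2^{1-k}+2k^{-2}$.
\item[\rm(b)] If the procedure is safe, then there are inputs, a schedule and a player who makes $t$ steps but has announced by then with probability at most $\sqrt{2/k}$.
\end{enumerate}
\end{Theorem}

\begin{Cor}\label{cor:consensus}
Every randomized binary consensus algorithm for $M$ processes with private coins, using registers or any of the other objects listed above, has expected individual step complexity at least $(1-o(1))\log^*M$ against an oblivious adversary. In the unit-cost snapshot model, the optimal complexity is $\Theta(\log^*M)$.
\end{Cor}

Two questions are not settled here. With registers alone, a gap remains between $\log^*M$ and $\log\log M$. Also, our elections require the players to name the leader. If each player only has to learn whether it has won, Giakkoupis and Woelfel \cite{GW} achieve $O(\log^*M)$ steps with registers. That task is trivial on our board, so our results give no lower bound for it.

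The iterated logarithm also occurs in Linial's lower bound for coloring a ring \cite{Linial}, where the obstacle is distance rather than asynchrony. Our proof shares with his the loss of one exponential per round. Two further ingredients have classical ancestors. Holding back pending writes is familiar from covering arguments \cite{BL}, and our choice of inputs is a continuous version of the bivalent initial configuration of \cite{FLP}.

\section{The proofs ...}\label{sec:proofs}

For a family $(Y_j)$ and an index set $A$, we write $Y_A:=(Y_j)_{j\in A}$. We put $G(x):=x^{21x}$ and denote its $t$-fold iterate by $G^t$.

\subsection{... of Theorem \ref{thm:core}}

We carry out the construction with general parameters, because it is used again for Theorem \ref{thm:names}. Let $m_0,\ldots,m_t\in\N$ with $m_0\le M$, let $K_1\ge\ldots\ge K_t\ge100$, and let $\delta_1,\ldots,\delta_t\in(0,1/3]$. Split $\{1,\ldots,L\}$, where $L:=m_0+\ldots+m_t$, into consecutive intervals $E_0,\ldots,E_t$ of lengths $m_0,\ldots,m_t$. Put $F_\ell:=E_\ell\cup\ldots\cup E_t$.

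The elements of $F_1$ are called \emph{slots} and serve as units of time. The elements of $E_0\cup\ldots\cup E_{t-1}$ are called \emph{moves}. The move $a\in E_0$ will be the first step of player $a$. A move $a\notin E_0$ will be the next step of the player who acted last in slot $a$.

For $1\le\ell\le t$, give each move $a\in E_{\ell-1}$ a \emph{release time} $R_a\in F_\ell\cup\{\infty\}$ with
\begin{equation}\label{eq:R}
\Prob\{R_a\le j\}\ =\ \delta_\ell K_\ell^{\,j-L},\qquad j\in F_\ell .
\end{equation}
All release times are independent of each other and of the data. Let
$$
J_j\ :=\ \{a:R_a\le j\}
$$
be the set of moves released up to slot $j$. Note that $a<R_a$, and that $J_j\subset E_0\cup\ldots\cup E_{\ell-1}$ for $j\in E_\ell$. We define \emph{views} recursively by
\begin{equation}\label{eq:Z}
Z_p:=X_p\quad(p\in E_0),\qquad Z_j:=\{(a,Z_a):a\in J_j\}\quad(j\in F_1).
\end{equation}
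The proof has four steps. We show that the views are almost uncorrelated, that they predict the release times, and that they therefore determine the true states with high probability. Then we choose the parameters.

\medskip\noindent
\textsc{Step 1. The views are almost uncorrelated.} Put
$$
\alpha_\ell\ :=\ 3\sum_{i=1}^{\ell}\big(K_i^{-1/2}+\delta_i\big),\qquad 0\le\ell\le t.
$$

\begin{Lemma}\label{lem:views}
If $A,B\subset E_t$ are nonempty sets at distance $d\ge1$ and $|f|,|g|\le1$, then
$$
|\Cov(f(Z_A),g(Z_B))|\ \le\ \alpha_{t-1}+3K_t^{-d/2}+3\delta_t\ \le\ \alpha_t.
$$
\end{Lemma}

\begin{proof}
We add the moves one interval at a time. Let $Z_j^0:=X_j$ for $j\in E_0$, and let $Z_j^0$ be constant for $j\in F_1$. For $1\le\ell\le t$ put
$$
Z_j^\ell\ :=\ \Big(Z_j^{\ell-1},\ \{(a,Z_a^{\ell-1}):a\in E_{\ell-1},\,R_a\le j\}\Big),\qquad j\in F_\ell .
$$
For $j\in E_\ell$, the variables $Z_j^\ell$ and $Z_j$ carry the same information. We prove by induction that
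\begin{equation}\label{eq:induction}
|\Cov(f(Z^\ell_A),g(Z^\ell_B))|\le\alpha_\ell
\quad\text{for all disjoint }A,B\subset F_\ell\text{ and }|f|,|g|\le1 .
\end{equation}
For $\ell=0$ this follows from the independence of the data.

Let $\ell\ge1$, and let $A,B\subset F_\ell$ have distance $d\ge1$. The families $Y:=(Z_j^{\ell-1})_{j\in F_{\ell-1}}$ and $R:=(R_a)_{a\in E_{\ell-1}}$ are independent. Write
$$
f(Z_A^\ell)=\varphi(R,Y),\qquad g(Z_B^\ell)=\psi(R,Y).
$$
The function $\varphi$ has the following two properties, and so has $\psi$ with $B$ in place of $A$.
\begin{itemize}\itemsep1pt
\item For fixed $Y$, it depends only on the indicators $\1\{R_a\le j\}$ with $a\in E_{\ell-1}$ and $j\in A$.
\item For fixed $R$, it depends only on the $Y_i$ with $i\in A\cup\{a\in E_{\ell-1}:R_a<\infty\}$.
\end{itemize}
Put $\bar\varphi(y):=\Erw\varphi(R,y)$ and $\bar\psi(y):=\Erw\psi(R,y)$. By the first property, Lemmas \ref{lem:tensor} and \ref{lem:single}(a) in the Appendix apply conditionally on $Y$. They give
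\begin{equation}\label{eq:c1}
\big|\Erw[\varphi(R,Y)\psi(R,Y)]-\Erw[\bar\varphi(Y)\bar\psi(Y)]\big|\ \le\ 3K_\ell^{-d/2}.
\end{equation}

Since $\Prob\{R_a<\infty\}=\delta_\ell\le1/2$, we can construct a copy $R'$ of $R$ such that $R_a$ and $R'_a$ are never both finite. We take the pairs $(R_a,R_a')$ independent of each other and of $Y$. Lemmas \ref{lem:tensor} and \ref{lem:single}(b), again applied given $Y$, yield
\begin{equation}\label{eq:c2}
\big|\Erw[\bar\varphi(Y)\bar\psi(Y)]-\Erw[\varphi(R,Y)\psi(R',Y)]\big|\ \le\ \tfrac32\delta_\ell .
\end{equation}
By the second property, for fixed $(R,R')$ the variables $\varphi(R,Y)$ and $\psi(R',Y)$ depend on disjoint sets of coordinates of $Y$. With $\hat\varphi(r):=\Erw\varphi(r,Y)$ and $\hat\psi(r):=\Erw\psi(r,Y)$, the induction hypothesis therefore gives
\begin{equation}\label{eq:c3}
\big|\Erw[\varphi(R,Y)\psi(R',Y)]-\Erw[\hat\varphi(R)\hat\psi(R')]\big|\ \le\ \alpha_{\ell-1}.
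\end{equation}
One more use of Lemmas \ref{lem:tensor} and \ref{lem:single}(b) shows that
\begin{equation}\label{eq:c4}
\big|\Erw[\hat\varphi(R)\hat\psi(R')]-\Erw\varphi(R,Y)\,\Erw\psi(R,Y)\big|\ \le\ \tfrac32\delta_\ell .
\end{equation}
Adding \eqref{eq:c1}--\eqref{eq:c4}, we bound the covariance by $\alpha_{\ell-1}+3K_\ell^{-d/2}+3\delta_\ell$. This proves \eqref{eq:induction} and, for $\ell=t$, the lemma.
\end{proof}

\noindent
\textsc{Step 2. A view predicts the release times.}
Fix a slot $j$. If $i\in J_j$ is itself a slot, then $i<j$ and so $J_i\subset J_j$. Unfolding \eqref{eq:Z}, we see that $Z_j$ carries exactly the information
\begin{equation}\label{eq:content}
J_j,\qquad (J_i)_{i\in J_j\setminus E_0},\qquad (X_p)_{p\in J_j\cap E_0}.
\end{equation}
For $a\in J_j$, let
$$
\tau_j(a)\ :=\ \min\big\{i\in\{j\}\cup(J_j\setminus E_0):\ a\in J_i\big\}
$$
be the earliest slot by which the view shows $a$ to have been released. This is a function of $Z_j$, and $R_a\le\tau_j(a)$.

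\begin{Lemma}\label{lem:guess}
Let $j\in E_\ell$ with $\ell\ge1$. For every move $a$, on the event $\{a\in J_j\}$,
$$
\Prob\{R_a\ne\tau_j(a)\mid Z_j\}\ \le\ 1/K_\ell\quad\text{a.s.}
$$
\end{Lemma}

\begin{proof}
Prescribe the values of all the sets in \eqref{eq:content}. The resulting event is an intersection, over all moves $b$, of events of the form $\{R_b\in I_b\}$ with deterministic intervals $I_b$. For $a\in J_j$, the right endpoint of $I_a$ is $\tau:=\tau_j(a)$. By independence, the conditional law of $R_a$ given $Z_j$ is its law given $\{R_a\in I_a\}$. We have $a\in E_{i-1}$ for some $i\le\ell$, so by \eqref{eq:R}
\[
\Prob\{R_a=\tau\mid R_a\in I_a\}\ \ge\ \Prob\{R_a=\tau\mid R_a\le\tau\}\ \ge\ 1-\frac1{K_i}\ \ge\ 1-\frac1{K_\ell}.\qedhere
\]
\end{proof}

\noindent
\textsc{Step 3. The schedule and the states.}
Let $b(j):=\max J_j$ whenever $J_j\ne\emptyset$. Call a slot $j\in E_\ell$ \emph{regular} if
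$$
J_j\cap E_{\ell-1}\ne\emptyset\quad\text{and}\quad R_{b(j)}=j .
$$
Then $b(j)\in E_{\ell-1}$. Also, $b$ is injective on the regular slots, since $j$ can be recovered as $R_{b(j)}$.

Suppose that all slots in $E_1\cup\ldots\cup E_{t-1}$ are regular. Define the \emph{owner} $\pi(a)$ of a move by $\pi(p):=p$ for $p\in E_0$ and $\pi(a):=\pi(b(a))$ otherwise. List the moves with $R_a<\infty$ in the lexicographic order of $(R_a,a)$, and replace each by its owner. The result is a schedule $\Sigma_0$ which depends on the release times only.

The moves owned by a player $p$ form a chain $p=a_0,a_1,\ldots$ with $a_\ell\in E_\ell$, $b(a_\ell)=a_{\ell-1}$ and $R_{a_{\ell-1}}=a_\ell<R_{a_\ell}$. Hence a released move in $E_{\ell-1}$ is the $\ell$th step of its owner. If $j$ is regular, the moves that precede $b(j)$ in the list are exactly those in $J_j\setminus\{b(j)\}$.

Now fix a procedure, and extend its rules arbitrarily to situations that cannot occur. We define \emph{ideal states} $\hat S_j$ recursively, without any regularity assumption. For $p\in E_0$, let $\hat S_p$ be the initial state of player $p$. For a slot $j\in E_\ell$ with $J_j\cap E_{\ell-1}=\emptyset$, let $\hat S_j$ be a dummy state. Otherwise, let $\hat S_j$ be the state reached from $\hat S_{b(j)}$ in one step, under the following two assumptions.
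\begin{itemize}\itemsep1pt
\item The earlier messages are those that the procedure posts from the states $\hat S_a$, $a\in J_j\setminus\{b(j)\}$.
\item Question (ii) is answered as if these messages had been posted in the lexicographic order of $(\tau_j(a),a)$.
\end{itemize}
Let $c(j)$ be the move whose message is returned in answer to (ii), if there is one. By induction, both $\hat S_j$ and $c(j)$ are functions of $Z_j$.

Call the slot $j$ \emph{good} if it is regular and if $R_{c(j)}=\tau_j(c(j))$ whenever $c(j)$ exists.

\begin{Lemma}\label{lem:states}
{\rm(a)} Suppose that all slots in $E_1\cup\ldots\cup E_{t-1}$ are good. Then, for every good slot $j$, the state of player $\pi(b(j))$ under $\Sigma_0$ just after the move $b(j)$ is $\hat S_j$.

{\rm(b)} For $j\in E_\ell$ with $\ell\ge1$,
$$
\Prob\{j\text{ is not good}\}\ \le\ \frac2{K_\ell}+\exp\big(-m_{\ell-1}\,\delta_\ell\,K_\ell^{\,1-|F_\ell|}\big).
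$$
\end{Lemma}

\begin{proof}
(a) We use induction on $j$. Just before a move $a\in J_j$, its owner is in state $\hat S_a$. This is clear for $a\in E_0$. Otherwise $a<j$ is a good slot and $b(a)$ is the preceding step of the same player, so the induction hypothesis applies. Hence the move $b(j)$ starts from $\hat S_{b(j)}$ and finds the assumed set of messages.

It remains to check the answer to (ii). Let $c:=c(j)$, and let $a\ne c$ be another earlier move whose message has the requested label. In the lexicographic order,
$$
(R_a,a)\ \le\ (\tau_j(a),a)\ <\ (\tau_j(c),c)\ =\ (R_c,c).
$$
So the message of $c$ is indeed the last one with this label.

(b) By \eqref{eq:R}, the exponential term bounds the probability that $J_j\cap E_{\ell-1}=\emptyset$. Outside this event we have $b(j)\in E_{\ell-1}$, so $R_{b(j)}\ge\min E_\ell$. Every slot in $J_j$ is smaller than $\min E_\ell$, and therefore $\tau_j(b(j))=j$. Now apply Lemma \ref{lem:guess} to the two moves $b(j)$ and $c(j)$, which are determined by $Z_j$.
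\end{proof}

\noindent
\textsc{Step 4. The parameters.} Take $m_t:=k$ and
\begin{equation}\label{eq:param}
m_{\ell-1}:=G(m_\ell),\qquad K_\ell:=m_\ell^{10},\qquad \delta_\ell:=m_\ell^{-10}
\end{equation}
for $1\le\ell\le t$. By \eqref{eq:cond} and Lemma \ref{lem:tower}, we have $m_0=G^t(k)\le M$. Since $m_{\ell-1}\ge2m_\ell$ for all $\ell$, we have $|F_\ell|\le2m_\ell$, and thus
$$
m_{\ell-1}\,\delta_\ell\,K_\ell^{\,1-|F_\ell|}\ \ge\ m_\ell^{21m_\ell-20m_\ell}\ \ge\ \log K_\ell .
$$
By Lemma \ref{lem:states}(b), a slot in $E_\ell$ fails to be good with probability at most $3m_\ell^{-10}$. Consequently,
\begin{equation}\label{eq:errors}
\eta:=\Prob\{\text{some slot is not good}\}\le3\sum_{\ell=1}^t m_\ell^{-9}\le6k^{-9},
\qquad
\alpha_t\le4\sum_{\ell=1}^t m_\ell^{-5}\le8k^{-5}.
\end{equation}

Let $j_1<\ldots<j_k$ be the elements of $E_t$. If all slots are regular, put $\Sigma:=\Sigma_0$ and $P_i:=\pi(b(j_i))$. These players are distinct and make exactly $t$ steps each. Otherwise, let $\Sigma$ consist of $t$ repetitions of $1,\ldots,k$, and put $P_i:=i$. This definition involves neither the procedure nor the data.

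A fixed player occurs in $\Sigma$ with probability at most $\delta_1+\eta\le k^{-3}$, which is assertion (a). Outside an event of probability $\eta$, we have $S_i=\hat S_{j_i}$ for all $i$. Changing two $[-1,1]$-valued variables on such an event changes their covariance by at most $6\eta$. Since $\hat S_j$ is a function of $Z_j$, Lemma \ref{lem:views} and \eqref{eq:errors} bound the covariance in (b) by
$$
\alpha_t+6\eta\ \le\ 8k^{-5}+36k^{-9}\ \le\ k^{-3},
$$
where we used $k\ge3$. \qed

\subsection{... of Proposition \ref{prop:records} and Theorems \ref{thm:time}, \ref{thm:names}}

\begin{proof}[Proof of Proposition \ref{prop:records}]
Let $\mathcal C_r$ be the set of tickets held by some player just after its $r$th step, and let $\mathcal C_0$ be the set of all tickets. The tickets posted in $r$th steps belong to $\mathcal C_{r-1}$. List them in the order of their first posting in such a step. This list is determined by the schedule and by the numbers $U_p^s$ with $s<r$.

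In its $r$th step, a player chooses from an initial segment of the list, so it adopts a ticket whose number $U^r$ is a record in the list. Conversely, such a ticket is kept by the first player who posts it. Given the earlier numbers, the record indicators are independent with means $1,1/2,1/3,\ldots$, by R\'enyi's theorem \cite{Renyi}. The list has length at most $|\mathcal C_{r-1}|$, with equality if all players make $t$ steps. Both claims follow by comparison with the monotone recursion \eqref{eq:N}.
\end{proof}

For the lower bounds we use the following observation. Let $D,D'$ be random variables with values in $\{0,1,\ldots,M\}$. Let $\chi(1),\ldots,\chi(M)$ be independent fair signs, independent of $(D,D')$, and put $\chi(0):=0$. Averaging over the signs gives
$$
\Erw\big[\Cov(\chi(D),\chi(D')\mid\chi)\big]\ =\ \Prob\{D=D'\ne0\}-\sum_{p=1}^M\Prob\{D=p\}\,\Prob\{D'=p\}.
$$
Therefore
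\begin{equation}\label{eq:signs}
\Prob\{D=D'\ne0\}\ \le\ \sup_{|f|\le1}|\Cov(f(D),f(D'))|+\max_{1\le p\le M}\Prob\{D=p\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:time}]
Run the election under the schedule of Theorem \ref{thm:core}, and let $D_i$ be the name announced by $P_i$. This name occurs in $\Sigma$, so $\Prob\{D_i=p\}\le k^{-3}$ for every $p$. By \eqref{eq:signs}, we get $\Prob\{D_i=D_j\}\le2k^{-3}$ for $i\ne j$. Hence $D_1,\ldots,D_k$ are distinct with probability at least $1-1/k$. As $\Sigma$ is independent of the data, at least $k$ names are announced with probability at least $1-1/k$ under some fixed schedule.

Choosing $k\ge3$ with $k>1/q$, we obtain $T_{\rm opt}(M,q)\ge\log^*M-\log^*(50k^2)$. The upper bound follows from Proposition \ref{prop:records} and the tightness of $T(M)-\log^*M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:names}]
The second inequality follows from Proposition \ref{prop:records}. By \eqref{eq:N} and Jensen's inequality, $\Erw N_M^{(r)}\le1+\log\Erw N_M^{(r-1)}$, which gives the third.

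For the first inequality, we run Steps 1--3 above with
$$
m_t:=k,\qquad K_t:=100,\qquad \delta_t:=k^{-2},\qquad m_{t-1}:=101^k,
$$
and with \eqref{eq:param} for $1\le\ell<t$. Here $k$ is the largest integer for which $m_0=G^{t-1}(101^k)\le M$. By Lemma \ref{lem:tower}, $k\sim\log^{(t)}M/\log101$ as $M\to\infty$. We use the schedule $\Sigma_0$ if it is defined, and an arbitrary one otherwise.

As in \eqref{eq:errors}, we have $\alpha_{t-1}=O(101^{-5k})$, and all slots in $E_1\cup\ldots\cup E_{t-1}$ are good with probability $1-o(1)$. By Lemma \ref{lem:states}(b), each slot in $E_t$ is good with probability at least $0.98-o(1)$.

For $j\in E_t$, let $\hat D_j$ be the name announced in the state $\hat S_j$ if that name lies in $J_j\cap E_0$, and let $\hat D_j:=0$ in all other cases. Then $\Prob\{\hat D_j=p\}\le\delta_1\le k^{-2}$ for $p\ge1$. Lemma \ref{lem:views} and \eqref{eq:signs} give
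$$
\Prob\{\hat D_i=\hat D_j\ne0\}\ \le\ 3\cdot10^{-|i-j|}+O(k^{-2}),\qquad i\ne j .
$$
Thus the number $Q$ of pairs $i<j$ in $E_t$ with $\hat D_i=\hat D_j\ne0$ satisfies $\Erw Q\le k/3+O(1)$.

Suppose that all slots before $E_t$ are good. By Lemma \ref{lem:states}(a), for each good $j\in E_t$ we then have $\hat D_j\ne0$, and this name is really announced. So the number of different names is at least the number of good slots in $E_t$ minus $Q$. Its expectation is at least $(0.98-1/3-o(1))k$, which exceeds $0.64k$ for large $M$. Since $0.64/\log101>1/8$, it remains to fix a schedule that does at least as well as the average.
\end{proof}

\subsection{... of Theorem \ref{thm:consensus} and Corollary \ref{cor:consensus}}

\begin{proof}[Proof of Theorem \ref{thm:consensus}]
Let the inputs be independent Bernoulli variables with mean $\theta\in[0,1]$, independent of the coins, and use the schedule of Theorem \ref{thm:core}. For each fixed $\theta$ the data $X_p$ are independent, so that theorem applies. Let $D_i\in\{0,1,\bot\}$ be the announcement of $P_i$ after $t$ steps, where $\bot$ means that there has been none. The probabilities
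$$
p_i^x(\theta)\ :=\ \Prob\{D_i=x\},\qquad x\in\{0,1\},
$$
are polynomials in $\theta$, and validity gives $p_i^1(0)=p_i^0(1)=0$. By the intermediate value theorem, we can fix $\theta$ such that
$$
\sum_{i=1}^kp_i^0(\theta)\ =\ \sum_{i=1}^kp_i^1(\theta)\ =:\ s .
$$
From now on we drop the argument $\theta$.

(a) Here $s=k/2$. Apply Theorem \ref{thm:core}(b) with $A=\{i\}$ and $B=\{i+1,\ldots,k\}$ for $i=1,\ldots,k-1$, and then the inequality of arithmetic and geometric means. For $x\in\{0,1\}$ this yields
$$
\Prob\{D_1=\ldots=D_k=x\}\ \le\ \prod_{i=1}^kp_i^x+(k-1)k^{-3}\ \le\ 2^{-k}+k^{-2}.
$$
Sum over $x$, and fix inputs and a schedule for which the probability of agreement is at most its average.

(b) For $i\ne j$, safety gives $\Prob\{D_i=0,D_j=1\}=0$, so $p_i^0p_j^1\le k^{-3}$ by Theorem \ref{thm:core}(b). Moreover $p_i^0p_i^1\le1/4$. Hence
$$
s^2\ =\ \sum_{i,j}p_i^0p_j^1\ \le\ \frac k4+\frac1k\ \le\ \frac k2 .
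$$
It follows that $\Prob\{D_i\ne\bot\}\le2s/k\le\sqrt{2/k}$ for some $i$. Conditioning on suitable values of the inputs and of $(\Sigma,P_i)$ proves the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:consensus}]
As explained in Section \ref{sec:consensus}, such an algorithm is a valid and safe procedure with one step per operation. Fix $k\ge3$ and put $t:=\log^*M-\log^*(50k^2)-1$. By Theorem \ref{thm:consensus}(b), for large $M$ the expected individual step complexity is at least $(1-\sqrt{2/k})\,t$. Let first $M$ and then $k$ tend to infinity. The upper bound $O(\log^*M)$ for unit-cost snapshots is the result of Aspnes \cite{Aspnes}.
\end{proof}

\section{Appendix}

\subsection{Maximal correlation}

The \emph{maximal correlation} of two random variables $U$ and $V$ is the least $r$ such that $|\Cov(u(U),v(V))|\le r\sqrt{\Var u(U)\Var v(V)}$ for all square-integrable $u(U)$ and $v(V)$. The first lemma is a form of Witsenhausen's theorem \cite{Wits}. We include the short proof.

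\begin{Lemma}\label{lem:tensor}
Let $(U_a,V_a)$, $1\le a\le m$, be independent pairs, each with maximal correlation at most $r$. If $f=f(U_1,\ldots,U_m)$ and $g=g(V_1,\ldots,V_m)$ take values in $[-1,1]$, then $|\Cov(f,g)|\le r$.
\end{Lemma}

\begin{proof}
Let $\mathcal F_a$ be generated by the first $a$ pairs, and put $\Delta_af:=\Erw[f|\mathcal F_a]-\Erw[f|\mathcal F_{a-1}]$. Given $\mathcal F_{a-1}$, the variable $\Delta_af$ is a centered function of $U_a$, and $\Delta_ag$ is a centered function of $V_a$. By the Cauchy--Schwarz inequality,
\[
|\Cov(f,g)|\le\sum_a|\Erw[\Delta_af\,\Delta_ag]|\le r\sum_a\|\Delta_af\|_2\|\Delta_ag\|_2\le r\sqrt{\Var f\,\Var g}\le r.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:single}
Let $F$ be a finite interval of integers with maximum $L$, let $K\ge100$, and let $0<\delta\le1/3$. Let $R$ take values in $F\cup\{\infty\}$, with $\Prob\{R\le j\}=\delta K^{j-L}$ for $j\in F$.
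\begin{enumerate}
\item[\rm(a)] If $A,B\subset F$ have distance $d\ge1$, then $(\1\{R\le j\})_{j\in A}$ and $(\1\{R\le j\})_{j\in B}$ have maximal correlation at most $3K^{-d/2}$.
\item[\rm(b)] If $R'$ has the same law as $R$ and the two are never both finite, then they have maximal correlation at most $\frac32\delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Put $q_j:=\Prob\{R\le j\}$ and $\kappa:=K^{-1/2}\le1/10$. Let $e_j$ be the indicator $\1\{R\le j\}$, normalized to have mean $0$ and variance $1$. For $i<j$,
$$
0\ \le\ \Erw e_ie_j\ =\ \sqrt{\frac{q_i(1-q_j)}{q_j(1-q_i)}}\ \le\ \kappa^{\,j-i}.
$$
The events $\{R\le j\}$ are nested. Hence centered functions of the two vectors have the form $u=\sum_{i\in A}x_ie_i$ and $v=\sum_{j\in B}y_je_j$. A symmetric matrix has operator norm at most its largest absolute row sum. With $|\cdot|$ denoting the Euclidean norm, we therefore get
$$
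|\Erw uv|\le\frac{2\kappa^d}{1-\kappa}|x||y|,\qquad
\Erw u^2\ge\frac{1-3\kappa}{1-\kappa}|x|^2,\qquad
\Erw v^2\ge\frac{1-3\kappa}{1-\kappa}|y|^2 .
$$
The correlation is thus at most $2\kappa^d/(1-3\kappa)\le3\kappa^d$.

(b) Consider $u(R)$ and $v(R')$. Subtracting constants, we may assume $u(\infty)=v(\infty)=0$. Then $u(R)v(R')=0$, so the covariance equals $-\Erw u(R)\,\Erw v(R')$. By the Cauchy--Schwarz inequality, $(\Erw u(R))^2\le\delta\,\Erw u(R)^2$. Equivalently,
$$
(\Erw u(R))^2\ \le\ \frac{\delta}{1-\delta}\Var u(R).
$$
The same holds for $v$, and $\delta/(1-\delta)\le\frac32\delta$.
\end{proof}

\subsection{Iterating $G$}

\begin{Lemma}\label{lem:tower}
Let $G(x)=x^{21x}$. For all $k\ge1$ and $t\ge0$,
$$
\log^*G^t(k)\ \le\ t+\log^*(50k^2).
$$
For fixed $t\ge0$, we have $\log^{(t+1)}G^t(x)\sim\log x$ as $x\to\infty$.
\end{Lemma}

\begin{proof}
Put $h(x):=50x^2$. For $x\ge1$,
$$
\log h(G(x))\ =\ \log50+42x\log x\ \le\ h(x).
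$$
Hence $\log^*h(G(x))\le1+\log^*h(x)$. Iterating and using $x\le h(x)$ gives the first claim. The second follows by induction on $t$ from $\log\log G(x)\sim\log x$.
\end{proof}

\end{document}
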